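\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{N-1}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\tr}{\operatorname{tr}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Curvature flows with a random forcing term]{Anisotropic mean curvature flows with a random forcing term: existence and uniqueness past singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

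\begin{document}

\begin{abstract}
We prove global existence, uniqueness and stability for the level set formulation of the mean curvature flow, Euclidean or with a smooth anisotropy, forced by a noise which is white in time and depends smoothly on space. Crystalline anisotropies are allowed when the noise is constant in space. In both cases we show that a nondegenerate noise almost surely prevents fattening, in every dimension and for every Lipschitz initial set.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns evolutions $t\mapsto E(t)$ of subsets of $\R^N$, $N\ge2$, whose outer normal velocity is
\begin{equation}\label{law}
V(x,t)=-\psi(\nu^{E(t)})\big(\kappa_\phi^{E(t)}(x)+g(x,t)\big).
\end{equation}
Here the norm $\phi$ is the \emph{surface tension}, $\kappa_\phi$ is the corresponding \emph{anisotropic mean curvature}, and the norm $\psi$, computed at the outer normal, is the \emph{mobility}. We are interested in forcing terms which are \emph{white in time},
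\begin{equation}\label{noise}
g(x,t)=g_0(x)+\sum_{k\ge1}g_k(x)\,\dot W_k(t),
\end{equation}
where the $W_k$ are independent Brownian motions and products are understood in the Stratonovich sense. Laws of this kind model phase boundaries subject to thermal fluctuations \cite{KO}. When $\phi$ and $\psi$ are Euclidean, \eqref{law}--\eqref{noise} is the stochastic mean curvature flow with spatially correlated noise.

For a bounded and spatially Lipschitz forcing term, the flow can be continued through its singularities by the level set method. For smooth anisotropies this goes back to \cite{CGG,ES}. Crystalline anisotropies were treated by Giga and Po\v z\'ar \cite{GP1,GP2}, and arbitrary norms by Chambolle, Morini, Novaga and Ponsiglione \cite{CMP,CMNP1}. In \cite{CMNP2}, which is our starting point, the latter authors recover their flow as a limit of regular ones, by estimating the distance between two evolutions uniformly in the regularization. These theories have two limitations. Their estimates involve $\int\|\nabla g(\cdot,t)\|_\infty\,dt$, which is infinite for \eqref{noise}. Moreover, the evolution of a given set is unique only up to \emph{fattening}, and fattening does occur, even for smooth initial sets \cite{BP,IW}.
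\smallskip

Let us review what is known about the stochastic problem. If the noise is constant in space, smooth solutions exist for a short time \cite{Fu,DLN,We}, and the pathwise viscosity theory of Lions and Souganidis \cite{LS1,LS2} provides a global level set flow. Spatial dependence is a well-known obstacle in that theory, see \cite{So,Se2}. It has been overcome when the noise acts linearly on the gradient, so that a change of variables removes it \cite{CFO}, and for certain Hamiltonians driven by a \emph{single} path \cite{FGLS,Se1,So}. Neither case contains \eqref{noise}. Yip \cite{Yip} constructed weak evolutions by alternating minimizing movements with random diffeomorphisms, and graphs are studied in \cite{EvR,DHR,WZ}. Recently Xu and Zhou \cite{XZ} treated a spatially dependent noise through the equation of the signed distance, which applies while the interface is smooth. To our knowledge, no global well-posedness result was available for \eqref{law}--\eqref{noise}, even in the Euclidean case.

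As for fattening, Dirr, Luckhaus and Novaga \cite{DLN} and Souganidis and Yip \cite{SY} showed on special initial sets that a spatially constant noise selects among the possible evolutions. This raised the question of whether noise restores uniqueness in general.
\smallskip

We address both problems. For smooth $\phi$ and $\psi$ we prove a comparison principle (Theorem~\ref{th:comp}) and deduce that the level set flow exists for all times, is unique, and is the limit of the flows with regularized noise (Theorems~\ref{th:exist} and~\ref{th:white}). The result holds in every dimension and for unbounded sets. It covers periodic noises with infinitely many modes, and also finitely many modes driven by any geometric rough path. No sign, smallness or commutation condition is imposed on the modes. For arbitrary, possibly crystalline, norms we construct the flow when the white part of $g$ is constant in space (Proposition~\ref{pr:crys}). We do not treat a crystalline anisotropy together with a spatially dependent white noise.

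In both settings we then prove that, if one mode of the noise does not vanish anywhere, there is almost surely no fattening (Theorem~\ref{th:fat}). The initial set need only satisfy a corkscrew condition, which holds for instance for finite unions of bounded Lipschitz domains. Thus the evolving set itself is unique, which is false without noise.

We now outline the method. In Section~\ref{sec:weak} we encode the noise by the flow $\Phi$ of its characteristics and define weak solutions, following \cite{LS1}, by test functions transported by $\Phi$. The main step is Lemma~\ref{lem:key} in Section~\ref{sec:key}. The usual doubling test function $|x-y|^2/\e$ is only known to stay smooth, when transported, for a time which vanishes with $\e$. We transport instead the tube $\{|x-y|\le r\}$. Since the equation is geometric, the tube keeps its shape for a time \emph{independent of $r$}, and a sup-convolution over it turns a subsolution for one noise into a subsolution for any nearby noise. For a single path, a fixed distance adapted to the Hamiltonian was used in \cite{FGLS,Se1}. With several modes there is in general no such distance, and our tubes replace it by one that moves with the noise. Sup-convolutions over variable balls go back to Caffarelli \cite{Ca}.

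In Sections~\ref{sec:comp} and~\ref{sec:ex} we deduce comparison and existence from the corresponding properties of regular flows, in the spirit of \cite{CMNP2}. Section~\ref{sec:crys} deals with general norms. Finally, in Section~\ref{sec:fat} we rule out fattening by combining comparison with a change of measure, as was done for semilinear equations in \cite{GyP}. The point is that a push of size $\sqrt\tau$ during the time interval $[0,\tau]$ carries the innermost evolution beyond the outermost one, at a cost which stays bounded as $\tau\to0$.

\section{Pathwise mean curvature flows}\label{sec:weak}

We write $B_r(x)$ for the closed Euclidean ball, $\hat p:=p/|p|$, and $\eta^\circ$ for the polar of a norm $\eta$. The space of bounded uniformly continuous functions is denoted by $BUC$. Moduli of continuity are continuous and nondecreasing.

Until Section~\ref{sec:crys} we assume that $\phi,\psi\in C^\infty(\R^N\setminus\{0\})$, and we set
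\[
a(p):=\psi(p)D^2\phi(p),\qquad F(p,X):=\tr(a(p)X).
\]
The matrix $a$ is nonnegative, even, smooth and zero-homogeneous, and $a(p)p=0$. Its square root $\sigma$ is Lipschitz on $\Sph$ \cite[Section~5.2]{SV}. Nothing else about $a$ will be used; in particular $a=0$ is allowed. We study the equation
\begin{equation}\label{pde}
u_t+H(x,\nabla u,t)=F(\nabla u,D^2u),
\end{equation}
with $H$ positively one-homogeneous in the gradient. For $H=-\psi(p)g(x,t)$, it says that the sublevel sets of $u$ move by \eqref{law}.

We call $H$ \emph{regular} if it is smooth for $p\ne0$, and bounded together with all its derivatives on $\R^N\times\Sph\times[0,T]$ for every $T$. For regular $H$ the following facts are classical \cite{CGG,GGIS,BSS}.
\begin{itemize}
\item[(V1)] For $u^0\in BUC(\R^N)$ there is a unique viscosity solution of \eqref{pde} with initial datum $u^0$ which belongs to $BUC(\R^N\times[0,T])$ for all $T$.
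\item[(V2)] Let $u$ be a bounded upper semicontinuous subsolution and $v$ a bounded lower semicontinuous supersolution on $\R^N\times[s,s')$. If $u(\cdot,s)\le u^0\le v(\cdot,s)$ for some $u^0\in BUC(\R^N)$, then $u\le v$.
\item[(V3)] Composition with a continuous nondecreasing function preserves subsolutions and supersolutions.
\end{itemize}

\subsection{The characteristic flow}

Let $M:=\R^N\times(\R^N\setminus\{0\})$. For a function on $M$ we denote by $\|\cdot\|_m$ the $C^m$ norm of its restriction to $\R^N\times\Sph$. If $H$ is regular, the system
\begin{equation}\label{char}
\dot x=\nabla_pH(x,p,t),\qquad \dot p=-\nabla_xH(x,p,t)
\end{equation}
defines diffeomorphisms $\Phi_{s,t}=(X_{s,t},P_{s,t})$ of $M$, which map the state at time $s\ge0$ to the state at time $t\ge0$. We call such a family a \emph{regular driver}. The maps $X_{s,t}$ and $P_{s,t}$ are positively homogeneous in $p$ of degree $0$ and $1$, respectively.

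\begin{definition}[Drivers]\label{def:driver}
We write $\Phi^n\to\Phi$ if
\[
\sup_{s,t\le T}\|\Phi^n_{s,t}-\Phi_{s,t}\|_m\to0\qquad\text{for all $m$ and $T$.}
\]
A \emph{driver} is a limit in this sense of regular drivers, extended to $M$ by homogeneity.
\end{definition}

Every driver satisfies
\begin{equation}\label{flow}
\Phi_{t,t'}\circ\Phi_{s,t}=\Phi_{s,t'},\qquad
\lim_{\tau\to0}\ \sup_{s,t\le T,\ |t-s|\le\tau}\|\Phi_{s,t}-\Id\|_m=0,
\end{equation}
as well as the identity between one-forms
\begin{equation}\label{contact}
P_{s,t}\cdot dX_{s,t}=p\cdot dx .
\end{equation}
Indeed, for a regular driver $\partial_t(P\cdot dX)=d(P\cdot\nabla_pH-H)=0$ by Euler's identity. All these properties pass to the limit. The limit takes values in $M$ because $|p|\le\|P^n_{t,s}\|_0\,|P^n_{s,t}(x,p)|$.

\begin{example}[White noise]\label{ex:white}
Let
\begin{equation}\label{white}
H=H_0(x,p)+\sum_{k\ge1}H_k(x,p)\dot W_k(t),\qquad \sum_{k\ge0}\|H_k\|_m^2<\infty\quad\text{for all }m,
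\end{equation}
where the $H_k$ are positively one-homogeneous in $p$ and periodic in $x$ with respect to a fixed lattice. With $H_k=-\psi g_k$, this includes every centered Gaussian $g$ which is white in time, stationary, and has a smooth periodic spatial covariance. By homogeneity, \eqref{char} amounts to a Stratonovich equation for $(x,\hat p)$ on a compact manifold and an integral for $\log|p|$. It therefore generates a stochastic flow $\Phi$ of smooth diffeomorphisms. Moreover, the flows obtained from the dyadic piecewise linear interpolations of the $W_k$ converge to $\Phi$ in probability, with all their space derivatives, locally uniformly in time \cite[Chapter~4 and Section~5.7]{Ku}. These flows are drivers, as one sees by mollifying in time. Hence $\Phi$ is almost surely a driver.
\end{example}

\begin{example}[Rough paths]\label{ex:rough}
Suppose that there are finitely many $H_k$, with $\|H_k\|_m<\infty$ for all $m$, not necessarily periodic. Then $(W_k)$ may be replaced by any geometric rough path. The flow of \eqref{char} is a driver, and it depends continuously on the rough path \cite[Chapter~11]{FV}.
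\end{example}

\subsection{The weak formulation}

Let $\Phi$ be a driver, $t_0\ge0$, and let $S_0$ be smooth near $x_0$, with $\nabla S_0(x_0)\ne0$. By \eqref{flow} and the inverse function theorem, the formula
\begin{equation}\label{transport}
S\big(X_{t_0,t}(x,\nabla S_0(x)),t\big)=S_0(x)
\end{equation}
defines a function $S$ near $(x_0,t_0)$, continuous together with all its space derivatives. We say that $S$ is \emph{transported} by $\Phi$. Differentiating \eqref{transport} and using \eqref{contact}, we see that the gradient of $S$ at the point appearing in \eqref{transport} is $P_{t_0,t}(x,\nabla S_0(x))$. In particular, $t_0$ may be replaced by any nearby time. We record three properties.
\begin{itemize}
\item[(T1)] If $\Phi$ is regular, $S$ is a smooth solution of $S_t+H(x,\nabla S,t)=0$.
\item[(T2)] If $\Phi^n\to\Phi$, the functions $S^n$ obtained from $S_0$ and $\Phi^n$ converge to $S$ with all space derivatives, uniformly near $(x_0,t_0)$.
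\item[(T3)] Let $S^\eta$ be obtained from $S_0+\eta|x-x_0|^2$, with $\eta>0$. Then $S^\eta\ge S$ near $(x_0,t_0)$.
\end{itemize}
For (T3), note that $S^\eta-S$ and its gradient vanish along the characteristic issued from $(x_0,\nabla S_0(x_0))$, while its spatial Hessian is positive near $(x_0,t_0)$.

We say that a function has a \emph{backward maximum} at $(x_0,t_0)$ if this point maximizes it on $B_\rho(x_0)\times[t_0-\rho,t_0]$ for some $\rho>0$. The next definition adapts that of \cite{LS1} to geometric equations.

\begin{definition}[Level set subsolutions and supersolutions]\label{def:sol}
A bounded upper semicontinuous function $u$ on $\R^N\times[s,s')$ is a \emph{subsolution} for the driver $\Phi$ if the following holds for all $x_0\in\R^N$, $t_0\in(s,s')$ and $c\in\R$:
\begin{itemize}
\item[(a)] if $S$ is transported by $\Phi$ and $u-S-ct$ has a backward maximum at $(x_0,t_0)$, then $c\le F(\nabla S,D^2S)(x_0,t_0)$;
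\item[(b)] if $u-ct$ has a backward maximum at $(x_0,t_0)$, then $c\le0$.
\end{itemize}
\emph{Supersolutions} are defined in the same way, with lower semicontinuity, backward minima and the opposite inequalities. A \emph{solution} is both a subsolution and a supersolution.
\end{definition}

Let $J(x,p):=(x,-p)$. Then $v$ is a supersolution for $\Phi$ if and only if $-v$ is a subsolution for the driver $J\circ\Phi\circ J$, which corresponds to $-H(x,-p,t)$. Statements about subsolutions therefore have counterparts for supersolutions.

\begin{definition}[Geometric solutions]\label{def:geo}
A closed set $E\subset\R^N\times[0,\infty)$ is a \emph{geometric solution} with closed initial datum $E^0$ if $-\chi_E$ is a supersolution, $-\chi_{\Int E}$ is a subsolution, $E(0)\subset E^0$ and $(\Int E)(0)\supset\Int E^0$. Here $\Int E$ is the interior relative to $\R^N\times[0,\infty)$.
\end{definition}

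\subsection{Viscosity solutions}

For regular drivers we recover the usual notion.

\begin{lemma}\label{lem:visc}
Let $H$ be regular, with driver $\Phi$. Every subsolution for $\Phi$ is a viscosity subsolution of \eqref{pde}. Conversely, every bounded continuous viscosity subsolution is a subsolution for $\Phi$.
\end{lemma}

\begin{proof}
The converse follows from (T1), because continuous viscosity subsolutions satisfy the viscosity inequality also at backward maxima.

Let $u$ be a subsolution for $\Phi$, and let $u-\vp$, with $\vp$ smooth, have a strict maximum at $(x_0,t_0)$ over a compact neighborhood $U$. If $\nabla\vp(x_0,t_0)\neq0$, let $S$ be transported from $\vp(\cdot,t_0)$. By (T1), for every $c<(\vp_t+H(\cdot,\nabla\vp,\cdot))(x_0,t_0)$ we have $\vp\le S+c(t-t_0)$ near $(x_0,t_0)$ for $t\le t_0$. Then (a) gives the viscosity inequality.

If $\nabla\vp(x_0,t_0)=0$, we must show that $\vp_t\le F^*(0,D^2\vp)$ at this point, where $F^*$ is the upper semicontinuous envelope. As in \cite{CGG}, set
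\[
\mu(\zeta):=\max_{U}\big(u(x,t)-\vp(x+\zeta,t)\big).
\]
The maximizers converge to $(x_0,t_0)$ as $\zeta\to0$. If, along a sequence $\zeta\to0$, some maximizer has $\nabla\vp(x+\zeta,t)\ne0$, we pass to the limit in the inequality already proved. Otherwise $\mu(\zeta')\ge\mu(\zeta)-C|\zeta'-\zeta|^2$ for all small $\zeta,\zeta'$, so $\mu$ is constant near $0$. Choosing $\zeta=x_0-x$, we find that $u(x,t)-\vp(x_0,t)$ has a local maximum at $(x_0,t_0)$, whence $\vp_t\le0$ by (b). Choosing $(x,t)=(x_0,t_0)$, we find $D^2\vp\ge0$, whence $F^*(0,D^2\vp)\ge0$.
\end{proof}

\section{Existence by approximation}

\subsection{The main estimate: change of driver}\label{sec:key}

The following lemma allows us to replace a driver by a nearby one, at the price of a small sup-convolution. No regularity in time enters its hypotheses.

\begin{lemma}\label{lem:key}
There is $\delta\in(0,1)$, depending only on $N$ and $a$, with the following property. Let $\Phi,\Psi$ be drivers, $r_0\in(0,1]$, and let $I=[s,s')$ be an interval of length at most $\delta$ such that, for all $t\in I$,
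\begin{equation}\label{close}
\|\Phi_{s,t}-\Id\|_3\le\delta,\qquad \|\Psi_{t,s}-\Id\|_2\le\delta,\qquad \|\Phi_{s,t}-\Psi_{s,t}\|_2\le\delta r_0 .
\end{equation}
If $u$ is a subsolution for $\Phi$ on $\R^N\times I$, there is a subsolution $\tilde u$ for $\Psi$ on $\R^N\times I$ such that, for all $y\in\R^N$ and $t\in I$,
\begin{equation}\label{tilde}
\tilde u(y,s)=\max_{B_{r_0}(y)}u(\cdot,s),\qquad \tilde u(y,t)\ge\max_{B_{r_0/4}(y)}u(\cdot,t).
\end{equation}
\end{lemma}

\begin{proof}
The constants $C$ and $C_1$ below depend only on $N$ and $a$. They do not depend on $\delta$, provided it is small.
\smallskip

\noindent\textit{Step 1: The tubes.}
Let $G_r(y,q):=(y+r\hat q,q)$. For $r\in[r_0/2,r_0]$ and $t\in I$ set
\[
\Gamma^r_t:=\Phi_{s,t}\circ G_r\circ\Psi_{t,s},\qquad
\Gamma^r_t(y,q)=:\big(y+r\alpha^r_t(y,q),\,q+r\beta^r_t(y,q)\big).
\]
By construction,
\begin{equation}\label{conj}
\Phi_{t,t'}\circ\Gamma^r_t=\Gamma^r_{t'}\circ\Psi_{t,t'} .
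\end{equation}
We have $\Gamma^r_t-\Id=(\Phi_{s,t}\circ G_r-\Psi_{s,t})\circ\Psi_{t,s}$ and
\[
\Phi_{s,t}\circ G_r-\Psi_{s,t}=\int_0^r\big(D_x\Phi_{s,t}\circ G_\rho\big)\,\hat q\;d\rho+(\Phi_{s,t}-\Psi_{s,t}).
\]
By \eqref{close}, the integrand is within $C\delta$ of $(\hat q,0)$ in the norm $\|\cdot\|_2$, and the last term has norm at most $2\delta r$. Therefore
\begin{equation}\label{ab}
\|\alpha^r_t-\hat q\|_2+\|\beta^r_t\|_2+\|\partial_r(r\alpha^r_t)-\hat q\|_0\le C\delta .
\end{equation}
For small $\delta$, the map $\alpha^r_t(y,\cdot)$ thus embeds $\Sph$ as a radial graph $\{R^r_t(y,e)e:e\in\Sph\}$, with $|R^r_t-1|\le1/2$. The function $R$ is smooth in $(y,e,r)$, and it is continuous in $t$ together with its derivatives in these variables. Define the closed tube
\[
D^r_t:=\big\{(y+\rho e,\,y):\ y\in\R^N,\ e\in\Sph,\ 0\le\rho\le rR^r_t(y,e)\big\}.
\]
Its boundary is the smooth hypersurface
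\[
\Sigma^r_t=\big\{(y+r\alpha^r_t(y,\nu),\,y):\ y\in\R^N,\ \nu\in\Sph\big\}.
\]
Since $q\cdot d\hat q=0$, the map $G_r$ satisfies \eqref{contact}, and hence so does $\Gamma^r_t$. This means that
\begin{equation}\label{normal}
\text{if }(x,p)=\Gamma^r_t(y,q),\text{ then }(p,-q)\text{ is normal to }\Sigma^r_t\text{ at }(x,y).
\end{equation}
This normal points outwards, because $p\cdot(x-y)>0$ by \eqref{ab}.

Let $r(t):=r_0e^{-\Lambda(t-s)}$ with $\Lambda:=2C_1$, where $C_1>0$ is the constant found in Step~3. We require that $\Lambda\delta\le\log2$, and we set
\[
\tilde u(y,t):=\max\big\{u(x,t):\ (x,y)\in D^{r(t)}_t\big\}.
\]
This function is bounded and upper semicontinuous, and it satisfies \eqref{tilde}.

To check Definition~\ref{def:sol}, suppose that
\begin{equation}\label{touch}
\tilde u(y,t)\le\tilde S(y,t)+c(t-t_0)\qquad\text{near }(y_0,t_0),\text{ for }t\le t_0,
\end{equation}
with equality at $(y_0,t_0)$, where $\tilde S$ is either constant or transported by $\Psi$. Let $\bar r:=r(t_0)$, and choose $x_0$ with $(x_0,y_0)\in D^{\bar r}_{t_0}$ and $u(x_0,t_0)=\tilde u(y_0,t_0)$.

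The $y$-component of the normal in \eqref{normal} does not vanish. Hence for each $(x,t)$ close to $(x_0,t_0)$ there is $y$ close to $y_0$ with $(x,y)\in D^{r(t)}_t$. If $\tilde S$ is constant, it follows that $u-ct$ has a backward maximum at $(x_0,t_0)$, so $c\le0$. This proves (b). From now on $\tilde S$ is transported by $\Psi$.
\smallskip

\noindent\textit{Step 2: A test function for $u$.}
If $y$ is near $y_0$ and $(x_0,y)\in D^{\bar r}_{t_0}$, then
\[
\tilde S(y,t_0)\ge\tilde u(y,t_0)\ge u(x_0,t_0)=\tilde S(y_0,t_0).
\]
Since $q_0:=\nabla\tilde S(y_0,t_0)\ne0$, the point $(x_0,y_0)$ lies on $\Sigma^{\bar r}_{t_0}$, and $q_0$ is an inner normal to the section $\{y:(x_0,y)\in D^{\bar r}_{t_0}\}$. By \eqref{normal} and homogeneity, $\Gamma^{\bar r}_{t_0}(y_0,q_0)=(x_0,p_0)$ for some $p_0$.

By (T3) we may replace $\tilde S$ with $\tilde S^\eta$, and let $\eta\to0$ at the end. We may thus assume that $y_0$ is a \emph{nondegenerate} minimum of $\tilde S(\cdot,t_0)$ on the hypersurface $\{y:(x_0,y)\in\Sigma^{\bar r}_{t_0}\}$. By the implicit function theorem, for $(x,t,r)$ near $(x_0,t_0,\bar r)$ the restriction of $\tilde S(\cdot,t)$ to $\{y:(x,y)\in\Sigma^r_t\}$ has exactly one critical point $Y^r(x,t)$ in a fixed neighborhood of $y_0$, and this point is its minimizer there. Set
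\[
S^r(x,t):=\tilde S(Y^r(x,t),t).
\]
This function and all its derivatives in $(x,r)$ are continuous in $(x,r,t)$. Near $(x_0,y_0)$ we have
\begin{equation}\label{order}
S^r(x,t)\le\tilde S(y,t)\quad\text{for }(x,y)\in\Sigma^r_t,\qquad\text{with equality if }y=Y^r(x,t).
\end{equation}
At the points of equality $(\nabla S^r,-\nabla\tilde S)$ is normal to $\Sigma^r_t$, so that by \eqref{normal}
\[
(x,\nabla S^r(x,t))=\Gamma^r_t(y,\nabla\tilde S(y,t))\qquad\text{for }y=Y^r(x,t).
\]
In particular $\nabla S^{\bar r}(x_0,t_0)=p_0$. Conversely, let $y$ be near $y_0$ and let $x$ be the first component of $\Gamma^r_t(y,\nabla\tilde S(y,t))$. Then $y$ is a critical point by \eqref{normal}, so $y=Y^r(x,t)$. That is,
\begin{equation}\label{param}
S^r\big(y+r\alpha^r_t(y,\nabla\tilde S(y,t)),t\big)=\tilde S(y,t).
\end{equation}
By \eqref{conj}, the maps $\Gamma^r_t$ send the characteristics of $\tilde S$ to trajectories of $\Phi$. These trajectories start on the graph of $\nabla S^r(\cdot,t_0)$, and $S^r$ is constant along them by \eqref{param}. Hence, for each fixed $r$, the function $S^r$ is transported by $\Phi$.

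Differentiating \eqref{param} in $r$ and using \eqref{ab}, we get at $(x_0,t_0,\bar r)$
\[
\partial_rS^r=-p_0\cdot\partial_r(r\alpha^r_{t_0})\le-\tfrac12|q_0| .
\]
Therefore $S^{r(t)}(x,t)=S^{\bar r}(x,t)+(b+o(1))(t-t_0)$ as $(x,t)\to(x_0,t_0)$, where $b\ge\frac12\Lambda\bar r|q_0|$. On the other hand, \eqref{touch} with $y=Y^{r(t)}(x,t)$ gives
\[
u(x,t)\le S^{r(t)}(x,t)+c(t-t_0)\qquad\text{near }(x_0,t_0),\text{ for }t\le t_0,
\]
with equality at $(x_0,t_0)$. Thus $u-S^{\bar r}-c't$ has a backward maximum at $(x_0,t_0)$ for every $c'<c+b$. With $A:=D^2S^{\bar r}(x_0,t_0)$, we conclude that
\begin{equation}\label{first}
c+\tfrac12\Lambda\bar r|q_0|\le F(p_0,A).
\end{equation}

\noindent\textit{Step 3: The curvature term.}
Let $\tilde A:=D^2\tilde S(y_0,t_0)$ and $\alpha:=\alpha^{\bar r}_{t_0}$. Fix $i$, and let $\xi$ and $\zeta$ be the $i$-th columns of $\sigma(p_0)$ and $\sigma(q_0)$. By \eqref{ab} we have $|\hat p_0-\hat q_0|\le C\bar r$, hence
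\[
|\zeta|\le C,\qquad|\xi-\zeta|\le C\bar r.
\]
Since $\xi\cdot p_0=\zeta\cdot q_0=0$, the vector $(\xi,\zeta)$ is tangent to $\Sigma^{\bar r}_{t_0}$ at $(x_0,y_0)$. So there is $\theta\perp q_0$ with
\[
\xi=\zeta+\bar r\big(D_y\alpha(y_0,\hat q_0)\zeta+D_q\alpha(y_0,\hat q_0)\theta\big),
\]
and $|\theta|\le C$ by \eqref{ab}. Consider the curve on $\Sigma^{\bar r}_{t_0}$ given by
\[
y(\lambda):=y_0+\lambda\zeta,\qquad x(\lambda):=y(\lambda)+\bar r\,\alpha(y(\lambda),\hat q_0+\lambda\theta).
\]
We have $x'(0)=\xi$ and, again by \eqref{ab}, $|x''(0)|\le C\bar r$. By \eqref{order}, the function $S^{\bar r}(x(\lambda),t_0)-\tilde S(y(\lambda),t_0)$ is maximal at $\lambda=0$, so
\[
A\xi\cdot\xi-\tilde A\zeta\cdot\zeta\le-p_0\cdot x''(0)\le C\bar r|q_0| .
\]
Summing over $i$ gives $F(p_0,A)\le F(q_0,\tilde A)+C_1\bar r|q_0|$. As $\Lambda=2C_1$, inequality \eqref{first} yields $c\le F(q_0,\tilde A)$, which is (a).
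\end{proof}

We fix such a $\delta$, so small that also $2\delta\sup\tr a\le1$. A first consequence is a bound on the displacement of the level sets.

\begin{corollary}\label{cor:speed}
Let $r\in(0,1]$ and let $I=[s,s')$ have length at most $\delta r^2$. Assume that $\|\Phi_{s,t}-\Id\|_3\le\delta r$ for $t\in I$. Then every subsolution $u$ for $\Phi$ satisfies
\[
u(x,t)\le\max_{B_{2r}(x)}u(\cdot,s)\qquad\text{for }x\in\R^N,\ t\in I .
\]
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:key} with $\Psi\equiv\Id$ and $r_0=r$. By Lemma~\ref{lem:visc}, $\tilde u\ge u$ is a viscosity subsolution of \eqref{pde} with $H=0$. For $f$ bounded, continuous and nondecreasing, $f(|y-x|^2+(t-s)/\delta)$ is a supersolution of the same equation in the variables $(y,t)$. By (V2), $\tilde u(x,t)\le\max_{B_r(x)}\tilde u(\cdot,s)$ as long as $t-s<\delta r^2$.
\end{proof}

\subsection{Comparison for different drivers}\label{sec:comp}

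We can now compare subsolutions and supersolutions, even when they correspond to different noises.

\begin{theorem}\label{th:comp}
Let $\Phi,\Psi$ be drivers and $T>0$. Choose $\tau\in(0,\delta/2]$ such that
\begin{equation}\label{tau}
\|\Phi_{s,t}-\Id\|_3,\ \|\Psi_{s,t}-\Id\|_3\le\delta/2\qquad\text{for }s,t\le T,\ |t-s|\le2\tau,
\end{equation}
and set
\[
\e:=\sup_{s,t\le T}\|\Phi_{s,t}-\Psi_{s,t}\|_2,\qquad C_*:=\frac3\delta\,12^{\lceil T/\tau\rceil}.
\]
Let $u$ be a subsolution for $\Phi$ and $v$ a supersolution for $\Psi$ on $\R^N\times[0,T)$. Assume that $u(\cdot,0)\le u^0\le v(\cdot,0)$, where $u^0\in BUC(\R^N)$ has modulus of continuity $\omega$. Then
\begin{equation}\label{est}
u(x,t)-v(y,t)\le\omega\big(C_*(|x-y|+\e)\big)
\end{equation}
whenever $t<T$ and $C_*(|x-y|+\e)<1$. In particular, $u\le v$ if $\Phi=\Psi$.
\end{theorem}

\begin{proof}
Let $m(r,t):=\sup\{u(x,t)-v(y,t):|x-y|\le r\}$. We claim that
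\begin{equation}\label{step}
m(r/12,t)\le m(r,s)\qquad\text{if }\ 3\e/\delta<r\le1,\quad s\le t\le s+\tau,\quad t<T .
\end{equation}
Set $r_0:=r/3$ and $I:=[s,\min\{s+2\tau,T\})$. If $\Theta$ is a regular driver close enough to $\Psi$, then \eqref{close} holds for both pairs $(\Phi,\Theta)$ and $(\Psi,\Theta)$. Lemma~\ref{lem:key} and its counterpart for supersolutions give a subsolution $\tilde u$ and a supersolution $\tilde v\le v$, both for $\Theta$, with
\[
\tilde u(x,s)\le\tilde v(y,s)+m(r,s)\qquad\text{for }|x-y|\le r/3 .
\]
Mollifying $x\mapsto\max_{B_{r/6}(x)}\tilde u(\cdot,s)$ at scale $r/6$, we obtain a bounded Lipschitz function which lies between $\tilde u(\cdot,s)$ and $\tilde v(\cdot,s)+m(r,s)$. By Lemma~\ref{lem:visc} and (V2), $\tilde u\le\tilde v+m(r,s)$ on $\R^N\times I$. Together with \eqref{tilde}, this proves \eqref{step}.

Let $\rho>0$ with $C_*(\rho+\e)\le1$. Applying \eqref{step} at most $\lceil T/\tau\rceil$ times, we find
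\[
m(\rho,t)\le m\big(C_*(\rho+\e),0\big)\le\omega\big(C_*(\rho+\e)\big).
\]
It remains to let $\rho\downarrow|x-y|$.
\end{proof}

The theorem applies equally from any initial time.

\subsection{Existence and uniqueness}\label{sec:ex}

We first check that Definition~\ref{def:sol} is stable.

\begin{lemma}\label{lem:stab}
Let $\Phi^n\to\Phi$, and let $u_n$ be uniformly bounded subsolutions for $\Phi^n$. Then
\[
u(x,t):=\limsup_{n\to\infty,\ (x',t')\to(x,t)}u_n(x',t')
\]
is a subsolution for $\Phi$.
\end{lemma}

\begin{proof}
Fix $(x_0,t_0)$ and choose, along a subsequence, $(x_n,t_n)\to(x_0,t_0)$ such that $u_n(x_n,t_n)\to u(x_0,t_0)$.

Suppose that $u-S-ct$ has a backward maximum at $(x_0,t_0)$. Replacing $S$ by $S^\eta$ and $c$ by $c-\eta$, we may assume that it is strict on $B_\rho(x_0)\times[t_0-\rho,t_0]$. With $S^n$ as in (T2), the maximizers of $u_n-S^n-ct$ on $B_\rho(x_0)\times[t_0-\rho,t_n]$ converge to $(x_0,t_0)$. They are backward maxima for large $n$, and (a) follows in the limit.

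Suppose that $u-ct$ has a backward maximum at $(x_0,t_0)$, and fix a small $r$. If $s<t_0$ is close to $t_0$, Corollary~\ref{cor:speed} gives $u_n(x_n,t_n)\le\max_{B_{2r}(x_n)}u_n(\cdot,s)$ for large $n$. Hence
\[
u(x_0,t_0)\le\max_{B_{2r}(x_0)}u(\cdot,s)\le u(x_0,t_0)+c(s-t_0),
\]
so $c\le0$.
\end{proof}

\begin{theorem}\label{th:exist}
For every driver $\Phi$ and every $u^0\in BUC(\R^N)$ there is a unique solution $u$ on $\R^N\times[0,\infty)$ with $u(\cdot,0)=u^0$. It has the following properties, for every $T>0$.

{\rm (i) (Regularity)} $u\in BUC(\R^N\times[0,T])$. If $u^0$ is Lipschitz, so is $u(\cdot,t)$, uniformly for $t\le T$.

{\rm (ii) (Stability)} If $\Phi^n\to\Phi$ and $u^0_n\to u^0$ uniformly, the corresponding solutions converge to $u$ uniformly on $\R^N\times[0,T]$.

{\rm (iii) (Comparison)} The solution is nondecreasing with respect to $u^0$.

{\rm (iv) (Geometricity)} If $f$ is continuous and nondecreasing, $f\circ u$ is the solution with initial datum $f\circ u^0$.
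\end{theorem}

\begin{proof}
Uniqueness and (iii) follow from Theorem~\ref{th:comp}. Let $\Phi^n\to\Phi$ be regular drivers, and let $u_n$ be the viscosity solutions given by (V1). They are solutions for $\Phi^n$ by Lemma~\ref{lem:visc}. By \eqref{flow}, one value of $\tau$ satisfies \eqref{tau} for all pairs $\Phi^n,\Phi^{n'}$ with $n,n'$ large. Then \eqref{est} shows that $(u_n)$ is a Cauchy sequence in $BUC(\R^N\times[0,T])$ for every $T$. Its limit is a solution by Lemma~\ref{lem:stab}. Properties (i) and (ii) follow from \eqref{est}, since constants can be added to solutions. Property (iv) follows from (V3) in the limit.
\end{proof}

Combining this with Example~\ref{ex:white}, we obtain the well-posedness of \eqref{law}--\eqref{noise}.

\begin{theorem}\label{th:white}
Let $H$ be as in \eqref{white}. Almost surely, for every $u^0\in BUC(\R^N)$, equation \eqref{pde} has a unique global solution $u$ with initial datum $u^0$ in the sense of Definition~\ref{def:sol}, and properties {\rm(i)--(iv)} hold. The process $u$ is adapted to the Brownian motions. The viscosity solutions obtained by replacing the $W_k$ with their dyadic piecewise linear interpolations converge to $u$ in probability, uniformly on $\R^N\times[0,T]$ for every $T$.
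\end{theorem}

\begin{proof}
Apply Theorem~\ref{th:exist} on the event that $\Phi$ is a driver. By \eqref{est}, the restriction of $u$ to $[0,t]$ depends continuously on the restriction of $\Phi$ to $[0,t]$, so $u$ is adapted. For an interpolated noise, Lemma~\ref{lem:visc} identifies the solution with the viscosity solution on each dyadic interval. The convergence is then a consequence of (ii).
\end{proof}

\subsection{Crystalline anisotropies}\label{sec:crys}

In this subsection $\phi$ and $\psi$ are arbitrary norms, and
\begin{equation}\label{const}
g(x,t)=g_0(x,t)+\dot w(t),\qquad w(0)=0,
\end{equation}
where $g_0$ is bounded, continuous, and $L$-Lipschitz in $x$ with respect to $\psi^\circ$. Let $u^0\in BUC(\R^N)$. For smooth $w$, a level set flow $u^w$ of \eqref{law} is constructed in \cite{CMNP1,CMNP2}. We only need the following two facts \cite[Lemma~2.6, Theorem~3.7 and Remark~3.8]{CMNP2}. If the norms are smooth and elliptic, meaning that they and their polars are $C^2$ away from the origin, then $u^w$ is the viscosity solution. If $\phi_n\to\phi$ and $\psi_n\to\psi$, the corresponding flows converge to $u^w$ locally uniformly.

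For \eqref{const}, the tubes of Lemma~\ref{lem:key} can be replaced by Wulff shapes whose radius depends only on time, and the estimate becomes independent of $\phi$. In the Euclidean case, continuity with respect to $w$ is due to Lions and Souganidis \cite{LS1,LS2}; see also \cite{DLN}.

\begin{proposition}\label{pr:crys}
Let $\omega$ be a modulus of continuity of $u^0$ with respect to $\psi^\circ$. For smooth $w,w'$ vanishing at $0$,
\begin{equation}\label{crysest}
\|u^w-u^{w'}\|_{L^\infty(\R^N\times[0,T])}\le\omega\big(2e^{2LT}\|w-w'\|_{L^\infty(0,T)}\big).
\end{equation}
Hence $w\mapsto u^w$ has a unique continuous extension to continuous paths.
\end{proposition}

\begin{proof}
By approximation we may assume that the norms are smooth and elliptic. Let $\e:=\|w-w'\|_{L^\infty(0,T)}>0$, $\rho(t):=2\e e^{2L(T-t)}$ and $r:=\rho+w'-w$. Then $0<r\le2\rho$ and $\dot w+\dot r+Lr\le\dot w'$. Set
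\[
\tilde u(y,t):=\max_{\psi^\circ(z)\le1}u^w(y+r(t)z,t).
\]
Let $\tilde u-\vp$ have a local maximum at $(y_0,t_0)$, and let $z$ realize $\tilde u(y_0,t_0)$. Then $y_0$ is a local minimum of $\vp(\cdot,t_0)$ on $\{y_0+r(t_0)(z-z'):\psi^\circ(z')\le1\}$, so $z\cdot\nabla\vp=\psi(\nabla\vp)$ at $(y_0,t_0)$. Testing $u^w$ with $\vp(x-r(t)z,t)$, we obtain at that point
\[
\vp_t\le F^*(\nabla\vp,D^2\vp)+\psi(\nabla\vp)\,(g_0+Lr+\dot w+\dot r).
\]
Thus $\tilde u$ is a viscosity subsolution for the forcing term $g_0+\dot w'$. By comparison, $u^w\le\tilde u\le u^{w'}+\omega(\rho(0))$. We conclude by exchanging $w$ and $w'$.
\end{proof}

For continuous $w$, we take this extension as the definition of the level set flow. By \eqref{crysest}, it is the locally uniform limit of the viscosity solutions along any simultaneous smooth and elliptic regularization of $\phi$ and $\psi$ and smoothing of $w$.

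\section{Uniqueness of the geometric evolution}\label{sec:fat}

We consider either of the following situations.
\begin{itemize}
\item[(A)] $\phi$ and $\psi$ are smooth, $H$ is as in \eqref{white}, and $H_1$ does not vanish on $\R^N\times\Sph$.
\item[(B)] $\phi$ and $\psi$ are arbitrary norms, and $g$ is as in \eqref{const} with $w=\gamma W_1$, $\gamma\ne0$. In this case we set $H_1:=-\gamma\psi$.
\end{itemize}
For a stationary periodic noise \eqref{noise}, the last condition in (A) holds as soon as the spatial average of $g$ is not deterministic. The noise may be arbitrarily weak.

\begin{definition}\label{def:cork}
Let $E^0\ne\emptyset,\R^N$ be equal to the closure of its interior. We say that $E^0$ satisfies the \emph{corkscrew condition} if one of the two sets $G=E^0$ and $G=\overline{\R^N\setminus E^0}$ has the following property: for some $\vartheta,r_*>0$, all $x\in G$ and all $r\le r_*$, the set $G\cap B_r(x)$ contains a ball of radius $\vartheta r$.
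\end{definition}

Finite unions of closed bounded Lipschitz domains satisfy this condition, as do Lipschitz subgraphs. So do the standard examples of instantaneous fattening, such as $\{x_1x_2\ge0\}$ or two tangent balls.

\begin{theorem}\label{th:fat}
Assume {\rm(A)} or {\rm(B)}. Let $E^0$ satisfy the corkscrew condition, let $u^0$ be its Euclidean signed distance, negative inside and truncated at $\pm1$, and let $u$ be the level set flow starting from $u^0$. Then, almost surely, $\{u=0\}$ has Lebesgue measure zero and
\begin{equation}\label{nofat}
\overline{\{u<0\}}=\{u\le0\},\qquad \Int\{u\le0\}=\{u<0\}\qquad\text{in }\R^N\times[0,\infty).
\end{equation}
\end{theorem}

\begin{proof}
Passing to $-u$ if necessary, we may assume that $G=E^0$ in Definition~\ref{def:cork}. Changing the sign of $W_1$, we may assume that $\inf_{\R^N\times\Sph}H_1>0$. Fix $\chi\in C^\infty_c(0,1)$ with $\chi\ge0$ and $\int\chi=1$. For $K\ge0$ and $\tau\in(0,1)$, define $h$ by
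\[
h(0)=0,\qquad \dot h(t)=K\tau^{-1/2}\chi(t/\tau).
\]
Then $h=K\sqrt\tau$ after time $\tau$, while $\|\dot h\|_{L^2}=K\|\chi\|_{L^2}$ does not depend on $\tau$. Let $u_K$ be the flow starting from $u^0$ when $W_1$ is replaced by $W_1+h$; for $K=0$ this is $u$. Let $z_K$ be the solution, with the same datum, of the deterministic equation
\begin{equation}\label{det}
z_t+\dot h(t)H_1(x,\nabla z)=F(\nabla z,D^2z)+\psi(\nabla z)g_0,
\end{equation}
where the last term is omitted in case (A).

In case (B), Steps 1--3 are carried out for smooth and elliptic norms close to $\phi,\psi$ and for smooth paths close to $W_1$. The constants are uniform in this approximation, so that their conclusion \eqref{push} passes to the limit.
\smallskip

\noindent\textit{Step 1: The effect of the push.}
We claim that there is $C_0$, independent of $K$ and $\tau$, such that
\begin{equation}\label{barrier}
\begin{aligned}
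z_K(x,\tau)&\le u^0(y)+C_0\sqrt\tau\qquad\text{if }|x-y|\le K\sqrt\tau/C_0,\\
z_0(x,\tau)&\ge u^0(x)-C_0\sqrt\tau .
\end{aligned}
\end{equation}
Let $\ell$ be the Euclidean norm in case (A), and $\ell=\phi^\circ$ in case (B). In both cases $F(\nabla\ell,D^2\ell)\le C/\ell$ and $H_1(\cdot,\nabla\ell)\ge c>0$. Hence, for $C'$ large,
\[
\zeta(x,t):=\ell(x-y)-c\,h(t)+C't/\sqrt\tau
\]
is a classical supersolution of \eqref{det} where $\ell(x-y)>\sqrt\tau$. For $t\le\tau$, the function $\bar\zeta:=\max\{\zeta,(C'+2)\sqrt\tau\}$ is constant where $\ell(x-y)<2\sqrt\tau$. As the equation is geometric, $\bar\zeta$ is a supersolution on $\R^N\times(0,\tau)$. Since $u^0$ is $1$-Lipschitz, comparison gives $z_K\le u^0(y)+C\bar\zeta$, which implies the first inequality. The second one follows from the symmetric barrier with $K=0$ and $y=x$.
\smallskip

\noindent\textit{Step 2: The effect of the noise.}
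We claim that for every $\eta>0$ there is $R$, \emph{independent of $K$}, such that for every $K$ and all sufficiently small $\tau$ (depending on $K$ and $\eta$)
\begin{equation}\label{near}
|u_K-z_K|\le R\sqrt\tau\quad\text{and}\quad|u-z_0|\le R\sqrt\tau\qquad\text{on }\R^N\times\{\tau\},
\end{equation}
with probability at least $1-\eta$. In case (B), this follows from \eqref{crysest} on an event of the form $\{\sup_{[0,\tau]}|W_1|<C_\eta\sqrt\tau\}$.

In case (A), let $\Phi$ be the driver of $u_K$ and $\Psi$ the regular driver of $\dot hH_1$. If $K\sqrt\tau\le1$, then $\|\Psi_{s,t}-\Id\|_m\le C_mK\sqrt\tau$. The process $\Xi_t:=\Psi_{t,0}\circ\Phi_{0,t}$ is the flow of the Stratonovich system with Hamiltonians $H_k\circ\Psi_{0,t}$, driven by the unshifted Brownian motions. Its coefficients satisfy the bounds in \eqref{white} uniformly in $t$, $K$ and $\tau$. The moment bounds for derivatives of stochastic flows \cite[Section~4.6]{Ku} and the Burkholder--Davis--Gundy inequality give, for all $j\ge 0$ and uniformly in $(x,p)\in\R^N\times\Sph$,
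\[
\EE\sup_{t\le2\tau}|D^j(\Xi_t-\Id)(x,p)|^2\le C_j\,\tau .
\]
By periodicity and the Sobolev embedding, $\EE\sup_{t\le2\tau}\|\Xi_t-\Id\|_3\le C\sqrt\tau$. Since $\Phi_{s,t}=\Psi_{0,t}\circ\Xi_t\circ\Xi_s^{-1}\circ\Psi_{s,0}$, for small $\tau$ we have
\[
\sup_{s,t\le2\tau}\|\Phi_{s,t}-\Psi_{s,t}\|_3\le C_\eta\sqrt\tau
\]
with probability at least $1-\eta/2$. On this event \eqref{tau} holds with $T=2\tau$ when $\tau$ is small, and Theorem~\ref{th:comp} applies with $C_*=432/\delta$. This gives the first inequality in \eqref{near}. The second one is the case $K=0$.
\smallskip

\noindent\textit{Step 3: Strict ordering.}
Set $R':=R+C_0+1$, and fix $K:=C_0R'(1+1/\vartheta)$. Let $\tau$ be small and assume \eqref{near}. If $u(x,\tau)\le\sqrt\tau$, then $u^0(x)\le R'\sqrt\tau$ by \eqref{barrier}, so $x$ is within distance $R'\sqrt\tau$ of $E^0$. The corkscrew condition with $r=R'\sqrt\tau/\vartheta$ provides $y$ such that
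\[
u^0(y)\le-R'\sqrt\tau,\qquad |x-y|\le R'(1+1/\vartheta)\sqrt\tau=K\sqrt\tau/C_0 .
\]
By \eqref{barrier} and \eqref{near}, $u_K(x,\tau)\le-\sqrt\tau$. Since $u_K\le1$ everywhere, we have proved that at time $\tau$
\begin{equation}\label{push}
u_K\le f(u),\qquad\text{where }f(\lambda):=-\sqrt\tau+2\lambda^+/\sqrt\tau .
\end{equation}
After time $\tau$ the functions $u_K$ and $f(u)$ solve the same equation. By comparison, \eqref{push} holds for all $t\ge\tau$. In particular, for these times $u\le0$ implies $u_K<0$.
\smallskip

\noindent\textit{Step 4: The push does not change the law in the limit.}
We work on the canonical space of $W=(W_k)$, and write $W+h$ for the path whose first component is shifted by $h$. We claim that, for every event $\mathcal A$ and fixed $K$,
\begin{equation}\label{law0}
\PP(W+h\in\mathcal A)\to\PP(\mathcal A)\qquad\text{as }\tau\to0 .
\end{equation}
The $\sigma$-fields $\mathcal G_\tau$ generated by the increments of $W$ after time $\tau$ increase, as $\tau\downarrow0$, to the whole $\sigma$-field. Hence there are $\mathcal A_\tau\in\mathcal G_\tau$ with $\PP(\mathcal A\triangle\mathcal A_\tau)\to0$. The event $\mathcal A_\tau$ is invariant under the shift. By the Cameron--Martin formula and the Cauchy--Schwarz inequality,
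\[
\PP(W+h\in\mathcal A\triangle\mathcal A_\tau)\le\exp\big(\tfrac12K^2\|\chi\|_{L^2}^2\big)\,\PP(\mathcal A\triangle\mathcal A_\tau)^{1/2}\to0,
\]
and \eqref{law0} follows.
\smallskip

\noindent\textit{Step 5: Conclusion.}
Let $Q\subset\R^N\times(0,\infty)$ be compact and nonempty, and let $\mathcal M(u)$ be either $\max_Qu$ or $\min_Qu$. By Step~3, for all small $\tau$,
\[
\PP(\mathcal M(u)\le0)\le\eta+\PP(\mathcal M(u_K)<0).
\]
We let $\tau\to0$, using \eqref{law0} with $\mathcal A=\{\mathcal M(u)<0\}$, and then $\eta\to0$. This gives $\PP(\mathcal M(u)=0)=0$.

Taking for $Q$ a single point and using Fubini's theorem, we see that $\{u=0\}$ is almost surely a null set. Taking for $Q$ all balls with rational center and radius, we see that almost surely $u$ takes both signs in every neighborhood of each of its zeros with $t>0$. The same is true at $t=0$, because $E^0$ is the closure of its interior. This proves \eqref{nofat}.
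\end{proof}

\begin{corollary}\label{cor:unique}
Assume {\rm(A)}, and let $E^0$ satisfy the corkscrew condition. Then almost surely there is exactly one geometric solution with initial datum $E^0$, namely $\{u\le0\}$.
\end{corollary}

\begin{proof}
If $E$ is a geometric solution, Theorem~\ref{th:comp} gives $-\chi_{\Int E}\le u\le1-\chi_E$. Hence $\{u<0\}\subset E\subset\{u\le0\}$, and $E=\{u\le0\}$ by \eqref{nofat}. Conversely, $-\chi_{\{u<0\}}$ is the decreasing limit of the solutions $\max\{-1,\min\{nu,0\}\}$, so it is a subsolution by Lemma~\ref{lem:stab}. In the same way $-\chi_{\{u\le0\}}$ is a supersolution. By \eqref{nofat}, $\{u\le0\}$ is a geometric solution.
\end{proof}

We end with three remarks.

\begin{remark}[Convergence of sets]
Under the assumptions of Theorem~\ref{th:fat}, let $u_n\to u$ locally uniformly, and let $E_n$ be any measurable sets with $\{u_n<0\}\subset E_n\subset\{u_n\le0\}$. Since $\{u=0\}$ is a null set, $\chi_{E_n}\to\chi_{\{u\le0\}}$ in $L^1_{\rm loc}$. In case (B), this means that the evolutions of $E^0$ with smooth anisotropies and smoothed noise almost surely converge to a single crystalline evolution, whatever the regularization.
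\end{remark}

\begin{remark}[Forcing terms which are not Lipschitz]
In case (B), let $u,u'$ start from the same $u^0\in BUC(\R^N)$ and correspond to $g_0,g_0'$, with $\|g_0-g_0'\|_\infty\le\e$. Both lie between the flows associated with $g_0\pm\e$, which are obtained from $u$ by adding a constant drift $\pm\e/\gamma$ to $W_1$. The total variation distance between the laws of these two paths on $[0,t]$ is at most $\e\sqrt t/|\gamma|$, so
\[
\EE|u(x,t)-u'(x,t)|\le2\|u^0\|_\infty\,\e\sqrt t/|\gamma| .
\]
The Lipschitz constants of $g_0$ and $g_0'$ do not appear. Thus the random variables $u(x,t)$ extend by continuity to all bounded uniformly continuous $g_0$, for which even a flat front may have several deterministic evolutions.
\end{remark}

\begin{remark}[Graphs]
By Theorem~\ref{th:exist}\,(iv) and Corollary~\ref{cor:speed}, the flow extends by truncation to unbounded Lipschitz data. Suppose that the $H_k$ in Example~\ref{ex:white} or~\ref{ex:rough} do not depend on $x_N$, and that $u^0=x_N-v^0(x')$ with $v^0$ Lipschitz. By uniqueness $u=x_N-v(x',t)$, and $v(\cdot,t)$ is Lipschitz by \eqref{est}. Hence Lipschitz graphs remain Lipschitz graphs for all times. In the Euclidean case this gives a global Lipschitz solution of
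\[
dv=\sqrt{1+|\nabla v|^2}\,\Big(\operatorname{div}\frac{\nabla v}{\sqrt{1+|\nabla v|^2}}\,dt+\sum_kg_k(x')\circ dW_k\Big),
\]
in every dimension and for a noise of any strength.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BSS} G.~Barles, H.~M. Soner and P.~E. Souganidis. Front propagation and phase field theory. \emph{SIAM J. Control Optim.} 31 (1993).

\bibitem{BP} G.~Bellettini and M.~Paolini. Two examples of fattening for the curvature flow with a driving force. \emph{Atti Accad. Naz. Lincei Rend. Lincei Mat. Appl.} 5 (1994).

\bibitem{Ca} L.~A. Caffarelli. A Harnack inequality approach to the regularity of free boundaries. Part I. \emph{Rev. Mat. Iberoamericana} 3 (1987).

\bibitem{CFO} M.~Caruana, P.~K. Friz and H.~Oberhauser. A (rough) pathwise approach to a class of non-linear stochastic partial differential equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 28 (2011).

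\bibitem{CMNP1} A.~Chambolle, M.~Morini, M.~Novaga and M.~Ponsiglione. Existence and uniqueness for anisotropic and crystalline mean curvature flows. \emph{J. Amer. Math. Soc.} 32 (2019).

\bibitem{CMNP2} A.~Chambolle, M.~Morini, M.~Novaga and M.~Ponsiglione. Generalized crystalline evolutions as limits of flows with smooth anisotropies. \emph{Anal. PDE} 12 (2019). Numbering as in arXiv:1711.04997.

\bibitem{CMP} A.~Chambolle, M.~Morini and M.~Ponsiglione. Existence and uniqueness for a crystalline mean curvature flow. \emph{Comm. Pure Appl. Math.} 70 (2017).

\bibitem{CGG} Y.-G. Chen, Y.~Giga and S.~Goto. Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations. \emph{J. Differential Geom.} 33 (1991).

\bibitem{DHR} N.~Dabrock, M.~Hofmanov\'a and M.~R\"oger. Existence of martingale solutions and large-time behavior for a stochastic mean curvature flow of graphs. \emph{Probab. Theory Related Fields} 179 (2021).

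\bibitem{DLN} N.~Dirr, S.~Luckhaus and M.~Novaga. A stochastic selection principle in case of fattening for curvature flow. \emph{Calc. Var. Partial Differential Equations} 13 (2001).

\bibitem{EvR} A.~Es-Sarhir and M.-K. von Renesse. Ergodicity of stochastic curve shortening flow in the plane. \emph{SIAM J. Math. Anal.} 44 (2012).

\bibitem{ES} L.~C. Evans and J.~Spruck. Motion of level sets by mean curvature. I. \emph{J. Differential Geom.} 33 (1991).

\bibitem{FGLS} P.~K. Friz, P.~Gassiat, P.-L. Lions and P.~E. Souganidis. Eikonal equations and pathwise solutions to fully non-linear SPDEs. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 5 (2017).

\bibitem{FV} P.~K. Friz and N.~B. Victoir. \emph{Multidimensional Stochastic Processes as Rough Paths}. Cambridge University Press, 2010.

\bibitem{Fu} T.~Funaki. Singular limit for stochastic reaction-diffusion equation and generation of random interfaces. \emph{Acta Math. Sin. (Engl. Ser.)} 15 (1999).

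\bibitem{GGIS} Y.~Giga, S.~Goto, H.~Ishii and M.-H. Sato. Comparison principle and convexity preserving properties for singular degenerate parabolic equations on unbounded domains. \emph{Indiana Univ. Math. J.} 40 (1991).

\bibitem{GP1} Y.~Giga and N.~Po\v z\'ar. Approximation of general facets by regular facets with respect to anisotropic total variation energies and its application to crystalline mean curvature flow. \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{GP2} Y.~Giga and N.~Po\v z\'ar. Viscosity solutions for the crystalline mean curvature flow with a nonuniform driving force term. arXiv:2006.04375.

\bibitem{GyP} I.~Gy\"ongy and \'E.~Pardoux. On the regularization effect of space-time white noise on quasi-linear parabolic partial differential equations. \emph{Probab. Theory Related Fields} 97 (1993).

\bibitem{IW} T.~Ilmanen and B.~White. Fattening in mean curvature flow. \emph{Ars Inven. Anal.} (2025).

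\bibitem{KO} K.~Kawasaki and T.~Ohta. Kinetic drumhead model of interface. I. \emph{Progr. Theoret. Phys.} 67 (1982).

\bibitem{Ku} H.~Kunita. \emph{Stochastic Flows and Stochastic Differential Equations}. Cambridge University Press, 1990.

\bibitem{LS1} P.-L. Lions and P.~E. Souganidis. Fully nonlinear stochastic partial differential equations. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 326 (1998).

\bibitem{LS2} P.-L. Lions and P.~E. Souganidis. Fully nonlinear stochastic partial differential equations: non-smooth equations and applications. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 327 (1998).

\bibitem{Se1} B.~Seeger. Homogenization of pathwise Hamilton--Jacobi equations. \emph{J. Math. Pures Appl.} 110 (2018).

\bibitem{Se2} B.~Seeger. Perron's method for pathwise viscosity solutions. \emph{Comm. Partial Differential Equations} 43 (2018).

\bibitem{So} P.~E. Souganidis. Pathwise solutions for fully nonlinear first- and second-order partial differential equations with multiplicative rough time dependence. In \emph{Singular Random Dynamics}, Lecture Notes in Math. 2253, Springer, 2019.

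\bibitem{SY} P.~E. Souganidis and N.~K. Yip. Uniqueness of motion by mean curvature perturbed by stochastic noise. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 21 (2004).

\bibitem{SV} D.~W. Stroock and S.~R.~S. Varadhan. \emph{Multidimensional Diffusion Processes}. Springer, 1979.

\bibitem{We} H.~Weber. On the short time asymptotic of the stochastic Allen--Cahn equation. \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 46 (2010).

\bibitem{WZ} Z.~Wu and A.~Zhang. Mean curvature flow with thermal fluctuations in dimensions two and higher. arXiv:2611.13703.

\bibitem{XZ} W.~Xu and S.~Zhou. Generalised stochastic curvature flow in $d\ge2$, and sharp interface limit for the stochastic Allen--Cahn equation with nonlinear diffusion. arXiv:2608.11695.

\bibitem{Yip} N.~K. Yip. Stochastic motion by mean curvature. \emph{Arch. Rational Mech. Anal.} 144 (1998).

\end{thebibliography}

\end{document}
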